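\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\SU}{\on{SU}}
\newcommand{\SL}{\on{SL}}
\newcommand{\End}{\on{End}}
\newcommand{\tr}{\on{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\Cu}{\mathsf{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[]{A uniform spectral gap for quantized moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

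\begin{abstract}
Let $G=\SU(2)$, and let $\Sigma$ be a closed surface of genus at least two, with a positive even number of marked points labeled by the defining representation. The level $k$ quantization of the moduli space of flat $G$-bundles is a projective unitary representation of the mapping class group. We prove that these representations have a spectral gap independent of $k$; that is, they form a family of quantum expanders. Without marked points, the same holds once finitely many curve operators are added to the generators. In the semi-classical limit we obtain a spectral gap for the action of the mapping class group on the moduli space itself.
\end{abstract}
\maketitle

\section{Introduction}
Let $G=\SU(2)$, and let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with a set $P$ of $n$ marked points, $n$ even. Given a level $k$, let $\mathcal O\subset G$ be the conjugacy class labeled by the fundamental weight. The fusion product $M=D(G)^g\circledast\mathcal O^n$ is a pre-quantized q-Hamiltonian space, whose symplectic quotient is a moduli space of flat $G$-bundles \cite{AMM}. Meinrenken \cite{Me} quantizes $M$ by a push-forward in twisted $K$-homology, and recovers the Verlinde number as the multiplicity $\mathcal Q(M)^G$.

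This number is the dimension of a Hilbert space $V_k$, on which the mapping class group $\Gamma_n$ of $(\Sigma,P)$ acts by a projective unitary representation $\varrho_k$ \cite{RT,BHMV}. The symmetry group is infinite and discrete, and the equivariant index theory of compact groups does not apply to it. Its action is known to have the following properties.
\begin{enumerate}
\item[(i)] $\Gamma_0$ acts ergodically on $X=\on{Hom}(\pi_1\Sigma,G)/G$ (Goldman \cite{Go97}).
\item[(ii)] For $n\ge2$, each $\varrho_k$ is irreducible (Koberda-Santharoubane \cite{KS}).
\item[(iii)] For $n=0$, the \emph{curve operators} $W_c$, which quantize the traces of holonomies along curves $c$, act irreducibly on $V_k$ (Bonahon-Wong \cite{BW}).
\end{enumerate}
These are qualitative statements. They leave open whether $\varrho_k$ becomes \emph{almost} reducible in the semi-classical limit $k\to\infty$.

We will show that it does not. Let $n\ge2$, and let $S$ be a finite generating set of $\Gamma_n$. Our main result, Theorem \ref{th:main}, gives a constant $\varepsilon>0$ such that
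\begin{equation}\label{eq:gap}
\max_{\gamma\in S}\|\varrho_k(\gamma)\,\xi\,\varrho_k(\gamma)^{-1}-\xi\|\ge\varepsilon\|\xi\|
\end{equation}
for \emph{all} levels $k$ and all $\xi\in\End(V_k)$ of trace zero. Here $\|\cdot\|$ is the Hilbert-Schmidt norm. Thus a fixed finite set of mapping classes defines a family of quantum expanders, in dimensions growing like $k^{3g-3}$. For $n=0$ we obtain the same estimate at all large levels, provided the commutators of $\xi$ with finitely many curve operators are included in the maximum (Theorem \ref{th:closed}). Letting $k\to\infty$, it follows that the action of $\Gamma_0$ on $L^2(X)$ has a spectral gap (Corollary \ref{cor:classical}). This sharpens (i).

For the torus, $\varrho_k$ is part of a Weil representation, and estimates of this kind come from Selberg's theorem on congruence subgroups. Freedman-Krushkal \cite{FK} studied almost invariant vectors for quantum representations in low genus. They found that such vectors exist for spherical braid groups, but not for the torus. In higher genus the images are in general infinite, and Selberg's theorem has no counterpart. As far as we know, no gap independent of the level had been established there. The question is also of interest for Kazhdan's property (T), which would imply \eqref{eq:gap} level by level with a uniform constant. In the opposite direction, Andersen \cite{An} proposed almost invariant vectors in the spaces $\End(V_k)$ for $n=0$ as a way of disproving property (T). By Theorem \ref{th:closed}, trace-free vectors of this kind cannot almost commute with the curve operators.

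The proof has two parts. Let $\hbar=\pi/(k+2)$, and suppose $\xi$ is almost invariant. If $n\ge2$, moving the marked points shows that $\xi$ almost commutes with the curve operators. In Section \ref{sec:dehn} we show that invariance under Dehn twists improves such a commutator estimate from $o(1)$ to $o(\hbar)$, after a small change of $\xi$. In Section \ref{sec:loc} we deduce that $\xi$ is almost a scalar. The main difficulty in the second part is to exclude concentration at the singular strata of $X$.

Our model is Margulis' construction of expanders from $\SL(2,\Z)\ltimes\Z^2$ \cite{Ma}, together with its quantum version due to Gross-Eisert \cite{GE}. Curve operators take the place of translations, and a Wronskian identity takes the place of the Fourier transform. The averaging argument in Section \ref{sec:dehn} is a form of Mautner's. The use of trace functions of simple curves goes back to Goldman-Xia \cite{GX}. A related mechanism, deriving spectral gaps for diffeomorphisms from expansion on the cotangent bundle, appears in DeWitt-Dolgopyat \cite{DD}.

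We do not prove \eqref{eq:gap} for $n=0$ without the curve operators, and we do not treat groups of higher rank. The constant $\varepsilon$ is obtained by compactness, and is not computed.

\section{Curve operators}\label{sec:curve}
In this Section we collect the facts about skein theory that will be needed, and set up the semi-classical limit. Explicit matrix elements are given in Appendix \ref{app:pants}.

\subsection{Skein algebras}
Put
\[ r=k+2,\qquad \hbar=\pi/r,\qquad A=-e^{i\hbar/2}. \]
Let $V_k$ be the space assigned in \cite{BHMV} to $\Sigma$, with all points of $P$ colored by $1$. For this choice of $A$ it is a Hilbert space. Conjugation by $\varrho_k$ is an honest action of $\Gamma_n$ on $\End(V_k)$. The kernel of $\Gamma_n\to\Gamma_0$ consists of braids in $\Sigma$.

Let $\Sk$ be the Kauffman bracket skein algebra of $\Sigma\setminus P$ over $\C[A^{\pm1}]$. Let $\T$ be the skein algebra of framed tangles in $\Sigma\times[0,1]$ with end points $P\times\{0,1\}$. There is a homomorphism $\Sk\to\T$, and $\T$ acts on $V_k$, compatibly with the action of $\Gamma_n$. For a simple closed curve $c\subset\Sigma\setminus P$, we let $W_c\in\Sk$ be \emph{minus} the class of $c$.

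Write $\pi=\pi_1\Sigma$. Let $\Ri$ be the ring of functions on $\on{Hom}(\pi,\SL(2,\C))$ generated by the traces $t_w(\rho)=\tr\rho(w)$, $w\in\pi$. The skein algebra of $\Sigma$ at $A=-1$ is isomorphic to $\Ri$, with a knot in the class $w$ corresponding to $-t_w$ \cite{Bu97,PS,CM}. We hence obtain a \emph{symbol map} $\sigma\colon\Sk\to\Ri$, with $\sigma(W_c)=t_c$.

\begin{proposition}\label{prop:skein}
\begin{enumerate}
\item Every element of $\T$ acts with a norm bounded independently of $k$. Adjoints are given, up to sign, by reflection in $[0,1]$, and $W_c^*=W_c$.
\item Every $t_w$ is the symbol of an element acting with norm at most $2$.
\item If $\sigma(s)=0$, then the image of $s$ in $\T$ is divisible by $A+1$.
\item For $s\in\Sk$ and $B\in\T$, the commutator $[s,B]$ is divisible by $A+1$. For $s,s'\in\Sk$ we have $[s,s']=(A+1)u$ with $u\in\Sk$, where $\sigma(u)$ is a fixed non-zero multiple of the Goldman bracket $\{\sigma(s),\sigma(s')\}$.
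\item $\Ri$ is generated by the functions $t_c$ for finitely many non-separating simple closed curves $c$.
\item If $n\ge2$, then $\T/(A+1)\T$ is spanned by braids.
\end{enumerate}
\end{proposition}
\begin{proof}
A tangle is a composition of braids, which act unitarily, and of cups and caps, which have norm at most $\sqrt2$. This gives (a). For (b), create a pair of points, move one of them along $w$, and annihilate the pair.

Modulo $A+1$, the class of a tangle is invariant under crossing changes. This gives the divisibility statements in (d). It also gives (c), since moving a strand across a point of $P$ is a crossing change in $\T$. For the Goldman bracket see \cite{BFK}. Part (e) is in \cite{Bu99,GX}: the curves used there run through each of $2g$ bands at most once, so they are non-zero in homology modulo $2$.

For (f), bring an arc with both ends at the top close to an arc with both ends at the bottom. The Kauffman relation expresses the tangle through two tangles with two more through-strands. In the same way, a closed component may be absorbed into a through-strand. A tangle consisting only of through-strands is a braid, up to crossing changes.
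\end{proof}

\subsection{The semi-classical limit}\label{subsec:limit}
Fix a sequence of levels $k\to\infty$ and a free ultrafilter on it. All limits, and the symbol $o(\cdot)$, refer to this ultrafilter. Constants $C$ do not depend on $k$. For each $k$ let $\E_k$ be a unitary representation of $\Gamma_0$, and put
\[ \K_k=\End(V_k)\otimes\E_k, \]
with the diagonal action of $\Gamma_n$. For $B\in\T$ let $L_B,R_B$ be the operators of left and right multiplication. Let $\K$ be the Hilbert space of bounded sequences $\zeta_k\in\K_k$, modulo null sequences. We often omit the index $k$.

By Proposition \ref{prop:skein}, the operator $L_s$ on $\K$ depends only on $\sigma(s)$. Thus $\Ri$ acts on $\K$, and each $t_w$ acts as a self-adjoint operator of norm at most $2$. A character of $\Ri$ is given by a semi-simple representation of $\pi$, and if all traces are bounded then this representation is conjugate into $G$. The joint spectrum is therefore contained in $X$. By the spectral theorem, bounded Borel functions on $X$ act on $\K$. This action is $\Gamma_n$-equivariant, and it commutes with all $L_B,R_B$ for $B\in\T$.

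\section{Dehn twists}\label{sec:dehn}
In this Section we show that a vector that is invariant under Dehn twists, and commutes with the curve operators up to $o(1)$, may be arranged to commute with them up to $o(\hbar)$.

\subsection{Two bimodules}
The argument will be used in two situations. In each there is a subsurface $F$, with skein algebra $\Sk_F$, and a finite set $\Cu$ of non-separating simple closed curves in $F$.
\begin{enumerate}
\item[(I)] $F=\Sigma\setminus P$, the functions $t_c$ for $c\in\Cu$ generate $\Ri$, and $L_s,R_s$ are as above.
\item[(II)] $F\subset\Sigma\setminus P$ is a one-holed torus, and $\Cu$ consists of three curves meeting pairwise once. The operator $L_s$ is as above, but $R_s$ is the scalar $\chi(s)$. Here $\chi$ is the character of $\Sk_F$ with
\[ \chi(W_c)=2\cos(\hbar/2) \]
for all non-separating simple closed curves $c\subset F$.
\end{enumerate}
To see that $\chi$ exists, recall from \cite{BP} that $\Sk_F$ is generated by the three curves $x_i$, with relations
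\[ Ax_ix_{i+1}-A^{-1}x_{i+1}x_i=(A^2-A^{-2})x_{i+2},\qquad i\in\Z/3. \]
These are satisfied by $x_i=A+A^{-1}$. By the Kauffman relation, all non-separating curves then have this same value. In particular, $\chi$ is invariant under Dehn twists.

In both cases, $L$ is a $*$-homomorphism and $R$ is a $*$-anti-homomorphism. They commute, and they are equivariant for the Dehn twists $T_c$ along curves in $F$. Put $\partial_s=L_s-R_s$, and write $\partial_c$ if $s=W_c$. Then
\begin{equation}\label{eq:leibniz}
\partial_{ss'}=L_s\partial_{s'}+R_{s'}\partial_s,\qquad
[\partial_s,\partial_{s'}]=\partial_{[s,s']},\qquad
[\partial_s,L_{s'}]=L_{[s,s']}.
\end{equation}
Define a positive operator $N\ge\hbar$ on $\K_k$ by
\[ N^2=\hbar^2+\sum_{c\in\Cu}\partial_c^2. \]
We write $O(\hbar N)$ for a sequence of operators $Q$ with $\|Q\zeta\|\le C\hbar\|N\zeta\|$.

\begin{lemma}\label{lem:energy}
For $s\in\Sk_F$ and $a\in\Cu$ there is a constant $C$ such that
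\[ \|\partial_s\zeta\|\le C\|N\zeta\|,\qquad \|N\partial_a\zeta\|\le C\|N^2\zeta\|. \]
\end{lemma}
\begin{proof}
Up to operators of norm $O(\hbar)$, the element $s$ acts on both sides as a polynomial in the $W_c$, $c\in\Cu$. The first estimate hence follows from \eqref{eq:leibniz}. It implies that $[\partial_s,\partial_{s'}]=O(\hbar N)$.

The second estimate is proved as in Nelson \cite{Ne}. Let $y=\|N\partial_a\zeta\|$. Then
\[ y^2=\la\partial_a^2\zeta,N^2\zeta\ra+\sum_{c}\big\la\partial_a\zeta,\big(\partial_c[\partial_c,\partial_a]+[\partial_c,\partial_a]\partial_c\big)\zeta\big\ra. \]
The first term is at most $y\|N^2\zeta\|$. In each of the other terms, move the leftmost factor to the other side of the inner product. This bounds them by $C\hbar\,y\|N\zeta\|\le Cy\|N^2\zeta\|$.
\end{proof}

\subsection{A trace identity}
Let $a$ be a non-separating simple closed curve. Choose generators of $\pi$ with
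\[ aba^{-1}b^{-1}\prod_{i=2}^g[a_i,b_i]=1, \]
and let $U\subset\pi$ be generated by $a$ and all $a_i,b_i$. The Dehn twist $T$ along $a$, taken in the appropriate direction, fixes $U$ and takes $b$ to $ba$. Let $J\subset\Ri$ be the ideal generated by all $t_{bw}$ with $w\in U$.

\begin{lemma}\label{lem:J}
We have $t_a^2-4\in J^2$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the $\Ri$-algebra of matrix valued functions spanned by $\rho\mapsto\rho(w)$, $w\in\pi$. In this algebra $w+w^{-1}=t_w$. Modulo $J\mathcal M$ we hence have $b^{-1}=-b$ and $w^{-1}b^{-1}=-bw$ for $w\in U$, that is, $bwb^{-1}=w^{-1}$. Since inversion is then an automorphism of the image of $U$, this image is abelian. The defining relation of $\pi$ becomes $a^2=1$. Thus $a-a^{-1}\in J\mathcal M$. Now take the trace of $(a-a^{-1})^2=t_a^2-4$.
\end{proof}

\subsection{Invariant vectors}
\begin{proposition}\label{prop:key}
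Let $\xi\in\K$ be fixed by $T_c$ for all $c\in\Cu$. In case \textup{(I)}, suppose $L_B\xi=R_B\xi$ for all $B\in\T$. In case \textup{(II)}, suppose $L_s\xi=R_s\xi$ for all $s\in\Sk_F$. Then $\xi$ is represented by a sequence $\xi_k$ with
\[ \|\partial_c\xi_k\|=o(\hbar),\qquad c\in\Cu. \]
\end{proposition}

\begin{proof}
Start with any representative. The main point is to show that
\begin{equation}\label{eq:claim}
\|N^{-1}\partial_a\xi\|\to0,\qquad a\in\Cu.
\end{equation}
Fix $a$, and use the notation of Lemma \ref{lem:J}. In case (II), take $b$ to be another curve in $\Cu$. Put
\[ \eta=N^{-2}\partial_a\xi,\qquad u=\partial_a\eta. \]
Since $\|N^{-1}\partial_a\|\le1$, the sequences $N\eta$, $\hbar\eta$ and $u$ are bounded. The square of the norm in \eqref{eq:claim} is $\la\xi,u\ra$. By Lemma \ref{lem:energy} we have $\|Nu\|\le C\|\partial_a\xi\|\to0$. Hence $L_su=R_su$ in $\K$, for all $s\in\Sk_F$.

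\emph{The Wronskian.} Let $w\in U$, with $w=1$ in case (II). Let $\beta_0\in\Sk_F$ be minus a knot in the class $bw$ whose projection crosses $a$ once, and put $\beta_m=T^m(\beta_0)$. Its symbol is $t_{ba^mw}$. By the Kauffman relation,
\[ W_a\beta_m\equiv\beta_{m+1}+\beta_{m-1}\mod(A+1)\Sk_F. \]
Consider the operators
\[ Y_m=L_{\beta_m}\partial_{\beta_{m+1}}-L_{\beta_{m+1}}\partial_{\beta_m}=T^mY_0T^{-m}. \]
Using \eqref{eq:leibniz} and Lemma \ref{lem:energy}, we find
\begin{equation}\label{eq:wronski}
\begin{split}
Y_m-Y_{m-1}&=L_{\beta_m}(\partial_{\beta_{m+1}}+\partial_{\beta_{m-1}})-(L_{\beta_{m+1}}+L_{\beta_{m-1}})\partial_{\beta_m}\\
&=L_{\beta_m}R_{\beta_m}\partial_a+O(\hbar N).
\end{split}
\end{equation}
For fixed $m$ the sequence $NT^m\eta$ is bounded, by Lemma \ref{lem:energy} applied to the twisted curves. Also, $T$ commutes with $\partial_a$. Summing \eqref{eq:wronski} therefore gives
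\begin{equation}\label{eq:sum}
\lim_k\la u,(Y_m-Y_0)T^m\eta\ra=\la f_mu,T^mu\ra,\qquad f_m=\sum_{l=1}^mt_{ba^lw}^2.
\end{equation}

The left hand side is bounded \emph{independently of $m$}. Indeed, $Y_mT^m\eta=T^mY_0\eta$ has norm at most $C\|N\eta\|$, while
\[ \la u,Y_0T^m\eta\ra=\la Y_0^*\eta,T^mu\ra+\la[Y_0^*,\partial_a]\eta,T^m\eta\ra. \]
By \eqref{eq:leibniz} and Lemma \ref{lem:energy}, we have $\|Y_0^*\eta\|\le C\|N\eta\|$ and $[Y_0^*,\partial_a]=O(\hbar N)$. Since $N\eta$ and $\hbar\eta$ are bounded, so are both terms.

\emph{Averaging.} At a point of $X$, the sequence $l\mapsto t_{ba^lw}$ has the form $\on{Re}(ze^{il\theta})$, with absolute value at most $2$. Hence $f_m/m$ converges boundedly to a $T$-invariant Borel function $f\ge0$ on $X$, which is positive wherever $t_{bw}\ne0$. Dividing \eqref{eq:sum} by $m$, we obtain $\la fu,T^mu\ra\to0$ as $m\to\infty$. Let $u^T$ be the projection of $u$ to the $T$-fixed vectors in $\K$. By the mean ergodic theorem,
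\[ \la fu^T,u^T\ra=\la fu,u^T\ra=0. \]
That is, $u^T$ is supported on the zero set of $t_{bw}$. Note that $\la\xi,u\ra=\la\xi,u^T\ra$, since $\xi$ is fixed by $T$.

In case (II), the vector $\xi$ is supported on the set where $t_b=2$. Hence $\la\xi,u\ra=0$.

In case (I), we conclude that $u^T$ is supported on the zero set $Z\subset X$ of the ideal $J$. This set is $T$-invariant, so $\la\xi,u\ra=\la1_Z\xi,u\ra$. By Lemma \ref{lem:J} and Proposition \ref{prop:skein}(c), there is an identity in $\T$,
\[ W_a^2-4=\sum_is_is_i'+(A+1)B,\qquad \sigma(s_i),\sigma(s_i')\in J. \]
Apply $L-R$ to this identity, and evaluate on $\eta$:
\[ (L_a+R_a)u=\sum_i\big(L_{s_i}\partial_{s_i'}\eta+R_{s_i'}\partial_{s_i}\eta\big)+(L_B-R_B)(A+1)\eta. \]
Here $L_a,R_a$ stand for $L_{W_a},R_{W_a}$. The sequences $\partial_{s_i}\eta$, $\partial_{s_i'}\eta$ and $(A+1)\eta$ are bounded, so this is an identity in $\K$. Pair it with $t_a1_Z\xi$. This vector is annihilated by the adjoints of $L_{s_i}$, $R_{s_i'}$ and $L_B-R_B$, so the right hand side gives zero. Since $t_a^2=4$ on $Z$, the left hand side gives $8\la1_Z\xi,u\ra$. This proves \eqref{eq:claim}.

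\emph{The representative.} Put $D=\sum_c\partial_c^2=N^2-\hbar^2$. By \eqref{eq:claim} and Lemma \ref{lem:energy},
\[ \la\xi,DN^{-2}\xi\ra=\sum_{c\in\Cu}\la N^{-1}\partial_c\xi,\,N\partial_cN^{-2}\xi\ra\to0. \]
Let $\xi'=\hbar^2N^{-2}\xi$. Both $\|\xi'-\xi\|^2$ and $\hbar^{-2}\la\xi',D\xi'\ra$ are at most $\la\xi,DN^{-2}\xi\ra$. Hence $\xi'$ is the desired representative.
\end{proof}

\section{Localization}\label{sec:loc}
Our goal in this Section is the following result.

\begin{theorem}\label{th:limit}
Suppose $\xi\in\K$ is fixed by $\Gamma_n$, and $L_B\xi=R_B\xi$ for all $B\in\T$. Then $\xi$ is represented by a sequence of the form $1\otimes v_k$, with $v_k\in\E_k$.
\end{theorem}

Let $\nu$ be the spectral measure of $\xi$ on $X$. The space $X$ has three strata: the central representations, the other reducible representations, and the irreducible ones. We examine them in turn.

\subsection{Central representations}
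\begin{lemma}\label{lem:central}
The measure $\nu$ vanishes on the central representations.
\end{lemma}
\begin{proof}
Let $x\colon\pi\to\{\pm1\}$ be a homomorphism. Since $g\ge2$, there is a one-holed torus $F\subset\Sigma\setminus P$ on which $x$ is trivial. The vector $\xi^x=1_{\{x\}}\xi$ satisfies the hypotheses of Proposition \ref{prop:key} in case (II). For curves $a,b\in\Cu$, it therefore has a representative with
\begin{equation}\label{eq:small}
\|(4-W_a-W_b)\xi^x_k\|=o(\hbar).
\end{equation}

On the other hand, choose a pants decomposition containing $a$ and $\partial F$. Fix all labels except the label $j$ of $a$. Then $W_a$ is diagonal, with entries $2\cos(j\hbar)$. The operator $W_b$ changes $j$ by $\pm1$, with matrix elements of absolute value at most $1$, by \eqref{eq:torus}. For a vector $v=(v_j)_{j\ge1}$ this gives
\[ \la v,(4-W_a-W_b)v\ra\ge\frac{4\hbar^2}{\pi^2}\sum_jj^2|v_j|^2+\sum_j(|v_{j+1}|-|v_j|)^2\ge\frac{2\hbar}{\pi}\|v\|^2, \]
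using \eqref{eq:heis}. Comparing with \eqref{eq:small}, we obtain $\xi^x=0$.
\end{proof}

\subsection{Absolute continuity}
Choose a pants decomposition of $\Sigma$ whose dual graph is a circle with $2g-2$ vertices, with every second edge doubled. Let $e_1,e_2$ be a pair of doubled edges, and $e_3$ an edge that is not doubled. Replace the curve $e_3$ by $n+1$ parallel copies, with one point of $P$ between any two consecutive copies. The result is a pants decomposition of $\Sigma\setminus P$, all of whose curves are non-separating in $\Sigma$.

For each embedded cycle $I$ of its dual graph, choose a simple closed curve $b^I$ meeting the curves of $I$ once, and missing the others. For $I'\subset I$, let $b^I_{I'}$ be the result of twisting $b^I$ once along each curve in $I'$. Take the set $\Cu$ in case (I) to contain all pants curves and all $b^I_{I'}$. From now on, $\xi_k$ is a representative as in Proposition \ref{prop:key}.

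\begin{lemma}\label{lem:ac}
On each of the two non-central strata, $\nu$ is a multiple of the Liouville measure.
\end{lemma}
\begin{proof}
For $c\in\Cu$ and $s\in\Sk$ we have $\la\xi_k,[\partial_c,L_s]\xi_k\ra=o(\hbar)$. By Proposition \ref{prop:skein}(d), this means that
\[ \int_X\{t_c,h\}\,d\nu=0,\qquad h\in\Ri. \]
Embed $X$ into $\R^{\Cu}$ by the functions $t_c$. The derivations $\{t_c,\cdot\}$ extend to polynomial vector fields, and by approximation the identity holds for all smooth functions $h$. Hence $\nu$ is invariant under the Hamiltonian flows of the $t_c$, which are the twist flows of \cite{Go86}. These flows preserve the strata. Each non-central stratum is a connected symplectic manifold, whose cotangent spaces are spanned by the $dt_c$. The density of $\nu$ relative to the Liouville measure is therefore a distribution with vanishing differential.
\end{proof}

Define angle functions $\theta_e\colon X\to[0,\pi]$ by $t_e=2\cos\theta_e$. For a non-separating curve $e$, the set where $\theta_e\in\{0,\pi\}$ meets each non-central stratum in a proper analytic subset. By the two Lemmas, it has $\nu$-measure zero.

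\subsection{Diagonal form}
Write $\xi_k$ as a matrix in the basis $|j\ra$ from Appendix \ref{app:pants}, and let $\phi(j)\in\E_k$ be its diagonal entries. If $j_e\ne j_e'$ and $\hbar j_e\in[\delta,\pi-\delta]$, then
\[ |2\cos(\hbar j_e)-2\cos(\hbar j_e')|\ge c_\delta\hbar. \]
Since $\|\partial_e\xi_k\|=o(\hbar)$, and $\nu$ has no mass where $\theta_e\in\{0,\pi\}$, it follows that the off-diagonal part of $\xi_k$ tends to zero. The measures $\sum_j\|\phi(j)\|^2\delta_{\hbar j}$ hence converge weakly to the distribution of the angles $\theta_e$ under $\nu$.

\begin{lemma}\label{lem:dirichlet}
Let $I$ be a cycle, $\eps\in\{\pm1\}^I$ and $\delta>0$. With $w_\eps$ as in \eqref{eq:amplitude},
\[ \sum_j|w_\eps(j)|^2\,\|\phi(j+\eps)-\phi(j)\|^2=o(\hbar^2), \]
where the sum is over all $j$ with $\hbar j_e\in[\delta,\pi-\delta]$ for $e\in I$.
\end{lemma}
\begin{proof}
Write $W_{b^I}=\sum_\eps W^\eps$, where $W^\eps$ shifts the labels by $\eps$. Let $\Theta_e$ be the diagonal operator with entries $\hbar j_e$. By \eqref{eq:eigen},
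\[ T_eW^\eps T_e^{-1}=e^{i(\eps_e\Theta_e-\hbar/2)}W^\eps. \]
Consider the map $Q\mapsto e^{i\hbar/2}T_eQT_e^{-1}-e^{-i\eps_e\Theta_e}Q$. It multiplies $W^\eps$ by $2i\eps_e\sin\Theta_e$, and it annihilates all components with the opposite sign at $e$. Apply these maps to $W_{b^I}$, for all $e\in I$. For any smooth function $\kappa$ with compact support in $(0,\pi)^I$, we obtain
\[ \kappa(\Theta)W^\eps=\sum_{I'\subset I}h_{I'}\,W_{b^I_{I'}}, \]
where the $h_{I'}$ are bounded, uniformly Lipschitz functions of the commuting operators $W_e$. Looking at matrix entries, $\|[h_{I'},\xi_k]\|\le C\sum_e\|\partial_e\xi_k\|$. Hence
\[ \|[\kappa(\Theta)W^\eps,\xi_k]\|=o(\hbar). \]
The $(j+\eps,j)$ entry of this commutator is $\kappa(\hbar(j+\eps))\,w_\eps(j)\,(\phi(j)-\phi(j+\eps))$.
\end{proof}

\subsection{Reducible representations}
\begin{lemma}\label{lem:reducible}
The measure $\nu$ vanishes on the reducible representations.
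\end{lemma}
\begin{proof}
Consider the two pairs of pants bounded by $e_1,e_2$. Their third boundary curves $d,d'$ are homologous in $\Sigma$. Let $x$ be reducible, so that $\theta_d=\theta_{d'}$ at $x$. It is enough to consider points where $\theta_{e_1},\theta_{e_2},\theta_d$ lie in $(0,\pi)$.

At such a point, exactly one of the four functions \eqref{eq:faces} vanishes, and it is the same one for both pairs of pants. For a labeling $j$, write its two values as $(2m+1)\hbar$ and $(2m'+1)\hbar$, and put $t=\min(m,m')$. There is a unique sign vector $\eps$ for the cycle $I=\{e_1,e_2\}$ that raises both $m$ and $m'$ by one. Suppose the four angles of $j$ are close to those of $x$. Then the labelings on the line $j+\Z\eps$ are parametrized by $t=0,1,2,\ldots$, and \eqref{eq:amplitude} gives
\[ |w_\eps(j)|^2\ge c\,\hbar^2(m+1)(m'+1)\ge c\,\hbar^2(t+1)^2. \]

On each line, multiply $\phi$ by a piecewise linear function of $t$, equal to $1$ for $\hbar t\le\delta$ and to $0$ for $\hbar t\ge2\delta$. Apply Hardy's inequality \eqref{eq:hardy}, and sum over all lines whose initial point has its four angles in a fixed small neighborhood of those of $x$. By Lemma \ref{lem:dirichlet},
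\[ \sum_{\hbar t\le\delta}\|\phi(j)\|^2\le o(1)+C\sum_{\delta\le\hbar t\le3\delta}\|\phi(j)\|^2, \]
with $C$ independent of $\delta$. Pass to the limit in $k$. The left hand side is at least the measure of the reducible points in a fixed neighborhood of $x$. The right hand side is at most $C$ times the measure of a closed shell, and these measures tend to zero as $\delta\to0$.
\end{proof}

\subsection{Irreducible representations}
\begin{proof}[Proof of Theorem \ref{th:limit}]
Let $\Delta\subset\R^{3g-3}$ be the polytope on which the functions \eqref{eq:faces} are non-negative, for all pairs of pants in the original decomposition of $\Sigma$. The angles map $X$ to $\Delta$. The pre-image of $\partial\Delta$ consists of representations that are reducible on some pair of pants. By Lemmas \ref{lem:central}, \ref{lem:ac} and \ref{lem:reducible}, it has $\nu$-measure zero.

Fix a convex body $K$ in the interior of $\Delta$. The labels of consecutive copies of $e_3$ differ by signs $\varsigma=(\varsigma_1,\ldots,\varsigma_n)$. Record a labeling by $\varsigma$ and by $3g-3$ integers, using the first copy of $e_3$. For large $k$ and fixed $\varsigma$, the labelings with angles near $K$ are the points of a coset of the lattice
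\[ \Lambda=\{(j_e)\in\Z^{3g-3}\colon\text{ the sum at every vertex is even}\}. \]
This lattice is generated by the cycles of the original graph, with arbitrary signs on their edges. Indeed, the cycles generate it modulo $2\Z^{3g-3}$, and every edge lies on a cycle.

Use the same sign on all copies of $e_3$. The resulting shifts preserve $\varsigma$, and by \eqref{eq:amplitude} they satisfy $|w_\eps|\ge c>0$ near $K$. Lemma \ref{lem:dirichlet} and the Poincar\'e inequality \eqref{eq:poincare} show that for each $\varsigma$, the function $\phi$ is at $\ell^2$-distance $o(1)$ over $K$ from a constant $v_\varsigma$.

Next take a cycle through $e_3$, with signs that change only once along the copies of $e_3$, at the $i$-th marked point. This shift reverses $\varsigma_i$. By \eqref{eq:amplitude}, the $i$-th marked point contributes a factor $\sin^2\hbar$ to $|w_\eps|^2$, and all other factors are bounded below. Lemma \ref{lem:dirichlet} then gives
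\[ \sum_j\|\phi(j+\eps)-\phi(j)\|^2=o(1) \]
over $K$. Since any two sign vectors are related by such reversals, all $v_\varsigma$ may be replaced by a single constant $v_k$.

Finally, let $K$ exhaust the interior of $\Delta$. Both the mass of $\phi$ outside $K$ and the proportion of labelings outside $K$ become arbitrarily small. Hence the distance from $\xi_k$ to $1\otimes\E_k$ tends to zero.
\end{proof}

\section{The spectral gap}
We can now prove the results described in the introduction. Throughout, $g\ge2$, and $\End_0$ denotes the endomorphisms of trace zero.

\begin{theorem}\label{th:main}
Let $n\ge2$ be even, and let $S$ be a finite generating set of $\Gamma_n$. There exists $\varepsilon>0$ such that
\[ \max_{\gamma\in S}\|\varrho_k(\gamma)\,\xi\,\varrho_k(\gamma)^{-1}-\xi\|\ge\varepsilon\|\xi\| \]
for all levels $k\ge1$ and all $\xi\in\End_0(V_k)$.
\end{theorem}
\begin{proof}
For each individual level, such a constant exists since $\varrho_k$ is irreducible \cite{KS}. If the Theorem were false, we would therefore obtain a sequence $k\to\infty$ and unit vectors $\xi_k\in\End_0(V_k)$, defining a $\Gamma_n$-fixed vector $\xi\in\K$. (Take $\E_k=\C$.) In particular, $L_B\xi=R_B\xi$ for all braids $B$. By Proposition \ref{prop:skein}(f), the same holds for all $B\in\T$. By Theorem \ref{th:limit}, the distance from $\xi_k$ to the scalars tends to zero. But this distance is $1$.
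\end{proof}

\begin{theorem}\label{th:closed}
Let $n=0$. Let $S$ be a finite generating set of $\Gamma_0$, and $\Cu$ a finite set of simple closed curves whose traces generate $\Ri$. There exist $\varepsilon>0$ and $k_0$ such that
\[ \max_{\gamma\in S}\|\gamma.\xi-\xi\|+\max_{c\in\Cu}\|[W_c,\xi]\|\ge\varepsilon\|\xi\| \]
for all $k\ge k_0$, all unitary representations $\E$ of $\Gamma_0$, and all $\xi\in\End_0(V_k)\otimes\E$.
\end{theorem}
\begin{proof}
Argue as before. For $n=0$ we have $\T=\Sk$, and this algebra is generated by the $W_c$ modulo $A+1$.
\end{proof}

\begin{corollary}\label{cor:classical}
The action of $\Gamma_0$ on $X$ has a spectral gap. That is, there exists $\varepsilon>0$ such that
\[ \max_{\gamma\in S}\|\gamma.h-h\|\ge\varepsilon\|h\| \]
for all $h\in L^2(X)$ of integral zero, relative to the Liouville measure.
\end{corollary}
\begin{proof}
Normalize the measure to have total mass $1$. By density we may assume that $h=\sigma(s)$. Let $\xi_k$ be the trace-free part of the action of $s$ on $V_k$, divided by $(\dim V_k)^{1/2}$. By March\'e-Narimannejad \cite{MN}, the normalized trace of any element of $\Sk$ converges to the integral of its symbol. Hence
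\[ \|\xi_k\|\to\|h\|,\qquad\|\gamma.\xi_k-\xi_k\|\to\|\gamma.h-h\|,\qquad\|[W_c,\xi_k]\|\to0. \]
Now apply Theorem \ref{th:closed}.
\end{proof}

The trace of $\varrho_k(\gamma)$ is, up to a phase, the Witten-Reshetikhin-Turaev invariant of the mapping torus of $\gamma$, containing the closed braid traced out by $P$. For $\gamma=1$ it is the Verlinde number $\mathcal Q(M)^G$. Our last result shows that the mean square of this invariant drops to about $1$ after $O(\log k)$ random steps.

\begin{corollary}
Let $n\ge2$. Let $\gamma_1,\gamma_2,\ldots$ be independent and uniformly distributed on a finite symmetric generating set of $\Gamma_n$ containing $1$. There exists $\lambda<1$ such that for all $k$ and $m$,
\[ \Big|\,\mathbb E\,|\tr\varrho_k(\gamma_1\cdots\gamma_m)|^2-1\Big|\le\lambda^m(\dim V_k)^2. \]
\end{corollary}
\begin{proof}
The expectation is the trace of the $m$-th power of the averaging operator on $\End(V_k)$. This operator is self-adjoint, and it fixes the scalars. By Theorem \ref{th:main}, and since $1$ is among the generators, its norm on $\End_0(V_k)$ is at most some $\lambda<1$ independent of $k$.
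\end{proof}

\begin{appendix}
\section{Pants decompositions}\label{app:pants}
We recall the standard formulas from \cite{BHMV,MV}; see also \cite{MP,De}. Fix a pants decomposition of $\Sigma\setminus P$. A \emph{labeling} assigns an integer $j_e$ to each of its curves, equal to the color plus one. The marked points have the label $2$. Put $\theta_e=\hbar j_e$. For a pair of pants with boundary angles $\theta_1,\theta_2,\theta_3$, consider the four functions
\begin{equation}\label{eq:faces}
\theta_2+\theta_3-\theta_1,\quad\theta_1+\theta_3-\theta_2,\quad\theta_1+\theta_2-\theta_3,\quad2\pi-\theta_1-\theta_2-\theta_3.
\end{equation}
We require that all of them are positive odd multiples of $\hbar$. The labelings index an orthonormal basis $|j\ra$ of $V_k$. With a suitable choice of direction for the twist,
\begin{equation}\label{eq:eigen}
W_e|j\ra=2\cos\theta_e\,|j\ra,\qquad T_e|j\ra=e^{i\hbar(j_e^2-1)/2}\,|j\ra.
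\end{equation}

Let $I$ be an embedded cycle in the dual graph, and $b$ a simple closed curve meeting the curves of $I$ once and missing the others. Then
\[ W_b|j\ra=\sum_{\eps\in\{\pm1\}^I}w_\eps(j)\,|j+\eps\ra. \]
For each pair of pants $v$ along the cycle, exactly two of the functions \eqref{eq:faces} change under the shift by $\eps$. Let $\ell_v,\ell_v'$ be their values at the midpoint $j+\frac12\eps$. Then
\begin{equation}\label{eq:amplitude}
|w_\eps(j)|^2=\frac{\prod_v\sin(\ell_v/2)\,\sin(\ell_v'/2)}{\prod_{e\in I}\sin\theta_e\,\sin(\theta_e+\eps_e\hbar)}.
\end{equation}
For a one-holed torus with boundary angle $\theta_3\in[\hbar,\pi-\hbar]$, and with $\bar\theta$ the angle at the midpoint, this becomes
\begin{equation}\label{eq:torus}
|w_\eps(j)|^2=\frac{\cos\theta_3-\cos2\bar\theta}{\cos\hbar-\cos2\bar\theta}\le1.
\end{equation}

\section{Discrete inequalities}
Let $(v_t)_{t\ge0}$ be a finitely supported sequence in a Hilbert space. Summation by parts gives
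\[ \sum_t\|v_t\|^2=\sum_t(t+1)\big(\|v_t\|-\|v_{t+1}\|\big)\big(\|v_t\|+\|v_{t+1}\|\big). \]
Applying the Cauchy-Schwarz inequality in two ways, one obtains the inequalities of Hardy and Heisenberg,
\begin{gather}
\sum_t\|v_t\|^2\le4\sum_t(t+1)^2\|v_{t+1}-v_t\|^2,\label{eq:hardy}\\
\Big(\sum_t\|v_t\|^2\Big)^2\le4\sum_t(t+1)^2\|v_t\|^2\ \sum_t\big(\|v_{t+1}\|-\|v_t\|\big)^2.\label{eq:heis}
\end{gather}

Let $\Lambda\subset\R^d$ be a lattice with a finite generating set $E$. Let $K,K'$ be convex bodies, with $K$ in the interior of $K'$. For small $\hbar$, and any Hilbert space valued function $\phi$ on a coset of $\Lambda$, one has the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\min_v\sum_{\hbar j\in K}\|\phi(j)-v\|^2\le C\hbar^{-2}\sum_{\eps\in E}\ \sum_{\hbar j\in K'}\|\phi(j+\eps)-\phi(j)\|^2.
\end{equation}
To see this, join any two points by a path with steps in $\pm E$, staying at bounded distance from the line segment between them. The paths have length $O(\hbar^{-1})$, and each step is used by $O(\hbar^{-d-1})$ of them. Now apply the Cauchy-Schwarz inequality along each path, and average over all pairs of points.
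\end{appendix}

\begin{thebibliography}{99}
\bibitem{AMM} A.~Alekseev, A.~Malkin, E.~Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. \textbf{48} (1998).
\bibitem{An} J.~E.~Andersen, \emph{Mapping class groups do not have Kazhdan's property (T)}, arXiv:0706.2184.
\bibitem{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, P.~Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995).
\bibitem{BW} F.~Bonahon, H.~Wong, \emph{The Witten-Reshetikhin-Turaev representation of the Kauffman bracket skein algebra}, Proc. Amer. Math. Soc. \textbf{144} (2016).
\bibitem{Bu97} D.~Bullock, \emph{Rings of $\SL_2(\C)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. \textbf{72} (1997).
\bibitem{Bu99} D.~Bullock, \emph{A finite set of generators for the Kauffman bracket skein algebra}, Math. Z. \textbf{231} (1999).
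\bibitem{BFK} D.~Bullock, C.~Frohman, J.~Kania-Bartoszy\'nska, \emph{Understanding the Kauffman bracket skein module}, J. Knot Theory Ramifications \textbf{8} (1999).
\bibitem{BP} D.~Bullock, J.~Przytycki, \emph{Multiplicative structure of Kauffman bracket skein module quantizations}, Proc. Amer. Math. Soc. \textbf{128} (2000).
\bibitem{CM} L.~Charles, J.~March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $\SU(2)$}, Comment. Math. Helv. \textbf{87} (2012).
\bibitem{De} R.~Detcherry, \emph{Asymptotic formulae for curve operators in TQFT}, Geom. Topol. \textbf{20} (2016).
\bibitem{DD} J.~DeWitt, D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, preprint (2025).
\bibitem{FK} M.~Freedman, V.~Krushkal, \emph{On the asymptotics of quantum $\SU(2)$ representations of mapping class groups}, Forum Math. \textbf{18} (2006).
\bibitem{Go86} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).
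\bibitem{Go97} W.~Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997).
\bibitem{GX} W.~Goldman, E.~Xia, \emph{Ergodicity of mapping class group actions on $\SU(2)$-character varieties}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.
\bibitem{GE} D.~Gross, J.~Eisert, \emph{Quantum Margulis expanders}, Quantum Inf. Comput. \textbf{8} (2008).
\bibitem{KS} T.~Koberda, R.~Santharoubane, \emph{Irreducibility of quantum representations of mapping class groups with boundary}, Quantum Topol. \textbf{9} (2018).
\bibitem{MN} J.~March\'e, M.~Narimannejad, \emph{Some asymptotics of topological quantum field theory via skein theory}, Duke Math. J. \textbf{141} (2008).
\bibitem{MP} J.~March\'e, T.~Paul, \emph{Toeplitz operators in TQFT via skein theory}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{Ma} G.~Margulis, \emph{Explicit constructions of expanders}, Problemy Pereda\v{c}i Informacii \textbf{9} (1973).
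\bibitem{MV} G.~Masbaum, P.~Vogel, \emph{$3$-valent graphs and the Kauffman bracket}, Pacific J. Math. \textbf{164} (1994).
\bibitem{Me} E.~Meinrenken, \emph{Twisted $K$-homology and group-valued moment maps}, arXiv:1008.1261.
\bibitem{Ne} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959).
\bibitem{PS} J.~Przytycki, A.~Sikora, \emph{On skein algebras and $\on{Sl}_2(\C)$-character varieties}, Topology \textbf{39} (2000).
\bibitem{RT} N.~Reshetikhin, V.~Turaev, \emph{Invariants of $3$-manifolds via link polynomials and quantum groups}, Invent. Math. \textbf{103} (1991).
\end{thebibliography}

\end{document}
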